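\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\newcommand{\PA}{\mathrm{PA}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cat}{{}^\frown}
\newcommand{\fl}[1]{\lfloor #1 \rfloor}
\newcommand{\mn}{\par\medskip\noindent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\title{Models of arithmetic determined by their order types,
and exponentials on their real closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

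\begin{document}
\maketitle

\begin{abstract}
We prove in ZFC that every model of Peano Arithmetic has an elementary
extension which is determined up to isomorphism, among all models of Peano
Arithmetic, by its order type. Hence distinct completions of Peano
Arithmetic have distinct classes of order types. This solves Friedman's
fourteenth problem and answers a question of Shelah. The main step is the
construction of $\lambda$-like models in which every continuous function
on the field of fractions is definable on some open set. It follows also
that the real closure of a model of Peano Arithmetic need not admit an
exponential, or even a restricted exponential, although it always admits a
left exponential.
\end{abstract}

\section{Introduction}

We begin by fixing our terminology for ordered fields and for models of
arithmetic. General references are \cite{Ku} for the former and
\cite{Ka,KS} for the latter.

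\begin{definition}
Let $F$ be an ordered field. We write $v$ for its natural valuation, $vF$
for the value group, $\mathcal{O}_F$ for the ring of finite elements and
$\mathcal{I}(F)$ for the ideal of infinitesimals. An \emph{exponential} on
$F$ is an isomorphism of ordered groups $(F,+)\to(F^{>0},\times)$. A
\emph{restricted exponential} is an isomorphism of ordered groups
$(\mathcal{I}(F),+)\to(1+\mathcal{I}(F),\times)$. A \emph{left
exponential} is an isomorphism of ordered groups from an additive
complement of $\mathcal{O}_F$ onto a multiplicative complement of the
positive units of $\mathcal{O}_F$. An \emph{integer part} of $F$ is a
discretely ordered subring which meets every interval $(x-1,x]$.
\end{definition}

Let $M$ be a model of Peano Arithmetic ($\PA$). We denote by $\Z(M)$,
$\Q(M)$ and $\A(M)$ the integers, the rationals and the real algebraic
numbers in the sense of $M$. The field $\A(M)$ is definable in $M$, is
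real closed, and contains $\Q(M)$ as a dense subfield (see
\cite[II.9]{Si}). Its elements of standard degree form the real closure
$R(M)$ of $\Q(M)$, which has $\Z(M)$ as an integer part. We identify
elements of these structures, and finite tuples of them, with their codes
in $M$.

\begin{definition}
\emph{Definable} means definable with parameters, and $\dcl$ denotes
definable closure. A subset of $M$ is \emph{$M$-finite} if it is definable
and bounded; it then has a code, and a number of elements, in $M$. An
extension $M\subseteq M'$ is an \emph{end extension} if $M$ is an initial
segment of $M'$. It is \emph{conservative} if the trace on $M$ of every
relation definable in $M'$ is definable in $M$. For a cardinal $\lambda$,
the model $M$ is \emph{$\lambda$-like} if $|M|=\lambda$ and every element
has fewer than $\lambda$ predecessors.
\end{definition}

If $I$ is an initial segment of $M$ closed under addition, then $M/I$
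denotes the ordered set obtained by identifying $x$ and $y$ whenever
$|x-y|\in I$.

\subsection{Motivation and Results}

How much does the order of a nonarchimedean structure remember of its
algebra? For countable structures it remembers very little. A countable
divisible ordered abelian group has a valuation basis, so it is determined
by its skeleton. For this reason every countable henselian ordered field
admits a restricted exponential \cite{Ku}. F.-V.~Kuhlmann, S.~Kuhlmann and
Lee \cite{KKL} carried the argument over to certain uncountable fields of
algebraic power series. They asked whether countability can be dropped
altogether.

Integer parts lead to sharper questions of the same kind.

\begin{example}\textbf{Small models of arithmetic.}
All countable nonstandard models of $\PA$ have the same order type. Two of
them have isomorphic real closures as soon as they have the same standard
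system \cite{DKS}. Two $\omega_1$-like models with the same standard
system have isomorphic ordered additive groups \cite{H}, and their real
closures have isomorphic value groups \cite{MSS}. In none of these cases
does the theory of the model play a role.
\end{example}

Carl, D'Aquino and S.~Kuhlmann \cite{CDK} proved that $R(M)$ admits a left
exponential for every nonstandard $M\models\PA$. They proposed $R(M)$ as
the natural candidate for an exponential field with integer part $\Z(M)$,
and asked whether a real closed field with a left exponential must admit
an exponential. Krapp \cite{Kr} showed that some exponential real closed
field has $\Z(M)$ as an integer part. One may take the completion of
$R(M)$; see \cite{J}.

The oldest question of this kind concerns the order alone. It is the
fourteenth problem of Friedman \cite{F}, taken up again as Problem~14 in
\cite{KS}:
\begin{quote}
\emph{Does the class of order types of the nonstandard models of a
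completion $T$ of $\PA$ depend on $T$?}
\end{quote}
Pabion \cite{P} showed that for uncountable $\kappa$ the order type
detects $\kappa$-saturation. Further results on order types are surveyed
by Bovykin and Kaye \cite{BK}. Shelah \cite[Question~0.3]{Sh2} asked for
more than Friedman: is there a nonstandard model which is isomorphic to
every model of $\PA$ with the same order type? Assuming
$\diamondsuit_{\aleph_1}$, he constructed models whose order type
determines the addition up to an isomorphism with finite errors. This is
the closest earlier result known to us.

\mn
We prove, with no set theoretic hypothesis, that \emph{every model of
$\PA$ has an elementary extension which is determined up to isomorphism by
its order type} (Theorem~\ref{main-order}). Thus the questions of Friedman
and Shelah have positive answers, witnessed in every completion of $\PA$.
The proof rests on Theorem~\ref{main-ldp}, which provides $\lambda$-like
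models $M$ such that all continuous functions on $\Q(M)$ are somewhere
definable. For these models $R(M)$ admits no exponential and no restricted
exponential (Theorem~\ref{main-exp}). So the two questions on exponentials
have negative answers even for real closures of models of true arithmetic.

Several ideas in the proof come from elsewhere. The construction of models
in which all isomorphisms of a given kind are definable, or locally
definable, goes back to Shelah \cite{Sh1}, who used diamond principles.
Mekler and Shelah \cite{MS} treated isomorphisms of ordered fields in ZFC
by means of the Black Box. We borrow their choice of cardinals and their
general plan: a map is destroyed by adjoining a point which can have no
image, and pointwise definability serves as an intermediate step. We have
to treat arbitrary continuous functions, and we may use only end
extensions. For this we employ the partition theorem of Halpern and
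L\"auchli \cite{HL} inside $\PA$. The order type of a model defined inside
another model, which we use in Lemma~\ref{inner}, was determined by
Bovykin and Kaye \cite{BK}.

\mn
Section~\ref{main-results} contains the precise statements. In
Section~\ref{technical} we develop the tools for building end extensions,
and in Section~\ref{construction} we use them to prove
Theorem~\ref{main-ldp}. In Section~\ref{recovering} we recover the
arithmetic operations from the order and prove Theorem~\ref{main-order}.
Section~\ref{applications} returns to exponentials and value groups. The
last two sections use only the statement of Theorem~\ref{main-ldp}.

\section{Main Results}
\label{main-results}

A \emph{box} of $M$ is a product of two nonempty open intervals of $\Q(M)$
with endpoints in $\Q(M)$. Continuity always refers to the order
topologies.

\begin{definition}[LDP]
A model $M$ of $\PA$ has the \emph{local definability property} (or LDP)
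if for every box $B$ and every continuous function $g:B\to\A(M)$ there is
a box $B'\subseteq B$ on which $g$ is definable in $M$.
\end{definition}

By adding a dummy variable, one obtains the same conclusion for functions
on intervals.

\begin{theorem}[Local definability]
\label{main-ldp}
Let $M_0\models\PA$, let $\kappa>|M_0|$ be a strong limit cardinal of
cofinality $\omega$, and put $\lambda=(2^\kappa)^+$. Then $M_0$ has a
$\lambda$-like elementary end extension with the LDP.
\end{theorem}

Our principal result is the following.

\begin{theorem}[Order types]
\label{main-order}
Every model of $\PA$ has a nonstandard elementary extension $M$ such that
for all $N\models\PA$,
\[ (N,<)\cong(M,<) \quad\Longrightarrow\quad
   (N,+,\times,<)\cong(M,+,\times,<)\,. \]
\end{theorem}

\begin{corollary}
Every completion of $\PA$ has arbitrarily large models whose order types
do not occur for any other completion.
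\end{corollary}

For real closures we obtain:

\begin{theorem}[Exponentials]
\label{main-exp}
If $M$ is a nonstandard model of $\PA$ with the LDP, then $R(M)$ admits
neither an exponential nor a restricted exponential. Every completion of
$\PA$ has such a model for which the residue field of $R(M)$ is
$\mathbb{R}$.
\end{theorem}

Let us explain how Theorem~\ref{main-order} follows from
Theorem~\ref{main-ldp}. Take a $\lambda$-like model $I$ with the LDP, and
an end extension $M$ such that $M/I$ contains a convex copy of $\Q(I)$.
Two elements of $M$ are identified in $M/I$ if and only if fewer than
$\lambda$ elements lie between them. So any $N$ with the same order type
has a quotient with the same convex subset. The Lipschitz functions
definable in $N$ induce continuous functions on this quotient, and by the
LDP these are somewhere definable in $I$. We apply this to addition, and
to two functions which display an initial segment of $N$ on every
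interval. It turns out that this initial segment is isomorphic to $I$.
Finally we repeat the argument for an increasing sequence of cardinals.

We shall quote three classical theorems.

\begin{proposition}
\label{classical}
Let $I\models\PA$.
\begin{enumerate}
\item[(i)] $I$ has a proper conservative elementary end extension of the
same cardinality \textup{(\cite[Theorem~2.2.8]{KS})}.
\item[(ii)] For every standard $k$, the model $I$ satisfies the statement
that the set of true $\Sigma_k$ sentences is consistent
\textup{(the reflection theorem; see \cite[I.4]{HP})}.
\item[(iii)] A theory which is definable in $I$ and consistent in the
sense of $I$ has a model which, together with its satisfaction relation,
is definable in $I$ \textup{(the arithmetized completeness theorem; see
\cite[13.2]{Ka})}.
\end{enumerate}
\end{proposition}

\begin{remark}
Theorem~\ref{main-order} does not say that a given order isomorphism
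preserves the operations. Indeed, every nonstandard model has nontrivial
order automorphisms which shift a single copy of $\Z$. Also, our models
are large. We do not determine the least cardinality of a nonstandard
model as in Theorem~\ref{main-order}.
\end{remark}

\section{Technical results}
\label{technical}

\subsection{Continuous selections}

The first lemma allows us to pass from boundedly many candidates for the
values of a continuous function to a definition.

\begin{lemma}
\label{selection}
Let $B$ be a box of $M\models\PA$ and let $g:B\to\A(M)$ be continuous. Let
$H\subseteq B\times\A(M)$ be definable and let $b\in M$. Suppose that for
every $z\in B$ the fibre $H_z$ contains $g(z)$ and has at most $b$
elements in the sense of $M$. Then $g$ is definable on some box.
\end{lemma}

\begin{proof}
For a box $C\subseteq B$ and a closed interval $J$ of $\A(M)$, call
$(C,J)$ \emph{full} if $H_z$ meets $J$ for every $z\in C$. Choose a box
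$C$ and an $M$-finite family of pairwise disjoint closed intervals
$(J_i)_{i<m}$ such that all $(C,J_i)$ are full, with $m$ as large as
possible. This can be done, since the condition is definable and implies
$m\leq b$.

Call $y$ \emph{persistent at $z$} if for every closed interval $J$ with
$y$ in its interior there is a box $C'\ni z$ such that $(C',J)$ is full.
This relation is definable. By continuity, $g(z)$ is persistent at $z$.

Let $z\in C$. An element persistent at $z$ lies in some $J_i$, for
otherwise we could shrink $C$ and add a small interval around it to the
family. No $J_i$ contains two elements persistent at $z$, for otherwise we
could shrink $C$ and replace $J_i$ by two small intervals around them.

Now fix $z_0\in C$, with $g(z_0)\in J_i$ say. The other intervals have
positive distance from $g(z_0)$. Hence $g$ takes its values in $J_i$ on a
box around $z_0$. On that box, $g(z)$ is the unique element of $J_i$ which
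is persistent at $z$.
\end{proof}

\subsection{Grids}

Fix a model $K$ of $\PA$. For $n\in K$, a subset of a box $B$ is
\emph{$n$-dense} in $B$ if it is nonempty and meets every box
$C\subseteq B$ whose code is at most $n$.

\begin{definition}
A \emph{grid} $\cA$ consists of a $K$-finite family of boxes
$(B_s)_{s\in L}$, an unbounded definable set $D\subseteq K$, and a
definable family of nonempty $K$-finite sets $A^l_s\subseteq B_s$, for
$l\in D$ and $s\in L$. We require that for each $n\in K$ and all
sufficiently large $l\in D$, every $A^l_s$ is $n$-dense in $B_s$.

A \emph{subgrid} is a grid with the same index set $L$, obtained by
shrinking $D$, the $B_s$ and the $A^l_s$. It is a \emph{thinning} if the
boxes are unchanged. For a tuple $\bar s=(s_1,\dots,s_k)$ of distinct
indices, with $k$ standard, a \emph{point of $\cA$ over $\bar s$} is a
tuple $(l,x_1,\dots,x_k)$ with $l\in D$ and $x_i\in A^l_{s_i}$.
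\end{definition}

Any $K$-finite family of smaller boxes gives a subgrid: intersect the
$A^l_s$ with them and discard a bounded part of $D$. We say that a
$K$-valued function \emph{tends to infinity} over $\bar s$ if for each
$n\in K$ it exceeds $n$ at all points over $\bar s$ with $l$ sufficiently
large.

\begin{proposition}
\label{canonical}
Let $\cA$ be a grid, $t(\bar a,l,x_1,\dots,x_k)$ a definable function with
values in $K$, and $b\in K$. There is a subgrid on which, for all
$\bar a\leq b$ and all $k$-tuples $\bar s$ of distinct indices,
$t(\bar a,\cdot)$ either is constant over $\bar s$ or tends to infinity
over $\bar s$.
\end{proposition}

This is a form of the Halpern--L\"auchli theorem. As we need it in an
arbitrary model of $\PA$, we include a proof. The induction in
Lemma~\ref{hl} is modelled on the one in \cite{HL}.

Fix a definable set $Z$ such that $t$, $D$ and the map sending $l$ to the
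code of $(A^l_s)_{s\in L}$ are recursive in $Z$, in the sense of $K$.
\emph{For the rest of this subsection, all grids and relations are
recursive in $Z$.} They are then given by indices in $K$, so
quantification over them is first order. Induction in $K$ therefore yields
the following principle.

\begin{itemize}
\item[$(\dagger)$] Consider a $K$-finite, uniformly definable list of
properties of grids, each inherited by subgrids. Suppose that for each
property, every subgrid of $\cA$ has a further subgrid with that property.
Then some subgrid of $\cA$ has all of them. The same holds with thinnings
in place of subgrids.
\end{itemize}

\begin{lemma}
\label{hl}
Let $\cA$ be a grid, let $\bar s=(s_1,\dots,s_j)$ be distinct indices,
with $j$ standard, and put $L'=L\setminus\{s_1,\dots,s_j\}$. Let
$\Phi(l,\bar x,Y)$ be a relation, where $Y=(Y_s)_{s\in L'}$ ranges over
coded families of $K$-finite sets. Assume that $\Phi$ is preserved when
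the $Y_s$ are replaced by subsets, and that:
\begin{itemize}
\item[$(*)$] for every thinning $\cA'$ of $\cA$, all boxes
$C_i\subseteq B_{s_i}$ and every $n\in K$, there are a point $(l,\bar x)$
of $\cA'$ over $\bar s$ with $x_i\in C_i$, and $n$-dense sets
$Y_s\subseteq A'^{\,l}_s$ for $s\in L'$, such that $\Phi(l,\bar x,Y)$.
\end{itemize}
Then there is a thinning $\cA'$ such that
$\Phi(l,\bar x,(A'^{\,l}_s)_{s\in L'})$ holds at every point $(l,\bar x)$
of $\cA'$ over $\bar s$.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $j=0$. Discarding a bounded part of $D$ gives
a thinning. So by $(*)$ we can search, by recursion on $n\in K$, for an
increasing sequence of elements $l_n\in D$ and for $n$-dense sets
$Y^n_s\subseteq A^{l_n}_s$ with $\Phi(l_n,Y^n)$. These form the required
thinning.

Let $j>0$, and write $\bar x=(\bar u,x)$ with $x=x_j$. For a set $X$,
placed at the index $s_j$, define
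\[ \Psi(l,\bar u,(X,Y)) \iff \Phi(l,\bar u,x,Y)\text{ for all }x\in X\,. \]
The conclusion of the lemma for $\Psi$ and $(s_1,\dots,s_{j-1})$ is the
desired conclusion for $\Phi$. By the induction hypothesis it suffices to
verify $(*)$ for $\Psi$. So fix a thinning $\cA'$, boxes
$C_1,\dots,C_{j-1}$, and $n$.

Let $\cB$ be $\cA'$ with the index $s_j$ deleted. For a box
$C\subseteq B_{s_j}$ define
\[ \Phi_C(l,\bar u,Y) \iff
   \Phi(l,\bar u,x,Y)\text{ for some }x\in A'^{\,l}_{s_j}\cap C\,. \]
A thinning of $\cB$ becomes a thinning of $\cA$ when the sets
$A'^{\,l}_{s_j}$ are put back. Hence $\Phi_C$ satisfies $(*)$ with respect
to every thinning of $\cB$. By the induction hypothesis and $(\dagger)$,
there is a thinning $\cB'$ of $\cB$ which satisfies the conclusion for
$\Phi_C$, simultaneously for $C=B_{s_j}$ and for all $C\subseteq B_{s_j}$
with code at most $n$.

Choose a point $(l,\bar u)$ of $\cB'$ with $u_i\in C_i$. Take $l$ so large
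that the sets of $\cB'$ at level $l$ are $n$-dense, and let $Y$ be the
family of those with indices in $L'$. Then
\[ X=\{x\in A'^{\,l}_{s_j} : \Phi(l,\bar u,x,Y)\} \]
is $n$-dense, and $\Psi(l,\bar u,(X,Y))$ holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{canonical}]
By $(\dagger)$ it suffices to treat one $\bar a$ and one $\bar s$. Suppose
that $t=t(\bar a,\cdot)$ is constant over $\bar s$ on no subgrid. Then for
each $m\in K$ the relation $t(l,\bar x)\neq m$ satisfies $(*)$ with
respect to every thinning of $\cA$. To see this, pass to the subgrid given
by the boxes $C_i$ and by large $l$. By Lemma~\ref{hl} and $(\dagger)$,
for each $n\in K$ there is a thinning on which $t>n$ over $\bar s$. So we
can search for an increasing sequence of elements $l_n\in D$ and for
$n$-dense sets $Y^n_s\subseteq A^{l_n}_s$ such that $t>n$ on
$\{l_n\}\times Y^n_{s_1}\times\dots\times Y^n_{s_k}$. On the resulting
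thinning, $t$ tends to infinity.
\end{proof}

\subsection{End extensions along a tree}
\label{tree}

Let $K_0\prec K_1\prec\cdots$ be a chain of proper elementary end
extensions of models of $\PA$, with union $K$. Choose
$c_n\in K_{n+1}\setminus K_n$. For real algebraic numbers $y,y'$ of an
elementary extension of $K$, write
\[ y\approx_n y' \quad\text{if}\quad
   |y-y'|<1/m \text{ for all positive } m\in K_n\,, \]
and $y\approx y'$ if this holds for all $n<\omega$. These are equivalence
relations. We apply them to pairs coordinatewise.

By a \emph{term} we mean a total function definable without parameters.
List all terms $t(a,a',l,x_1,\dots,x_k)$, for all $k<\omega$, in a
sequence of type $\omega$. We define a grid $\cA_n$ of $K_n$ for each
$n<\omega$. The same formulas then define grids in the larger models. The
index set $L_n$ of $\cA_n$ will consist of sequences of length $n$, so we
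can write $B_s$ and $A^l_s$ without ambiguity.

Let $\cA_0$ be any grid with $L_0=\{\emptyset\}$ and
$B_\emptyset=(0,1)^2$. Given $\cA_n$, work in $K_{n+1}$ and put
\[ L_{n+1}=\{s\cat z : s\in L_n,\ z\in B_s,\
   \text{the code of $z$ is at most }c_n\}\,. \]
Thus $s\cat z\in L_{n+1}$ for every $z\in B_s$ which lies in $K_n$. Attach
to $s\cat z$ the box of those points of $B_s$ whose coordinates differ
from those of $z$ by less than $1/c_n$, together with the traces of the
sets $A^l_s$ on this box. After discarding boundedly many $l$, among them
all $l\leq c_n$, we have a grid. Apply Proposition~\ref{canonical} to each
of the first $n$ terms in turn, with parameters $a,a'\leq c_n$. The result
is $\cA_{n+1}$.

Let $l_n$ be the least level of $\cA_n$, that is, the least element of its
set $D$. For $s\in L_n$ let $w(s)$ be the element of $A^{l_n}_s$ with
least code. The function $w$ is definable on each $L_n$.

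A \emph{branch} is a sequence $r=(z_0,z_1,\dots)$ of length $\omega$ such
that $r|n=(z_0,\dots,z_{n-1})\in L_n$ for all $n$. Take a variable $c$,
and a variable $x_r$ for each branch $r$. Let $p$ be the set of formulas
$\varphi(c,x_{r_1},\dots,x_{r_k})$ over $K$ such that for some $n$ the
$r_i|n$ are distinct and $\varphi$ holds in $K$ at all points of $\cA_n$
over $(r_1|n,\dots,r_k|n)$. If this is so for $n$, then it is so for all
larger $n$. Hence $p$ is finitely satisfiable in $K$.

Realize $p$ in an elementary extension of $K$, using the same letters for
the realizations. For a set $S$ of branches put
\[ K(S)=\dcl\bigl(K\cup\{c\}\cup\{x_r:r\in S\}\bigr)\,. \]
This is an elementary extension of $K$, since $\PA$ has definable Skolem
functions.

\begin{lemma}
\label{extension}
Let $S$ and $S'$ be sets of branches.
\begin{enumerate}
\item[(i)] $K(S)$ is a proper end extension of $K$, with $c>K$. If
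$r=(z_0,z_1,\dots)$ is a branch, then $x_r\in B_\emptyset$ and
$x_r\approx_n z_n$ for all $n$.
\item[(ii)] Let $h$ be an $\A$-valued term, let $a\in K$, and let
$r_1,\dots,r_k$ be distinct branches. Suppose that the absolute value of
$y=h(a,c,x_{r_1},\dots,x_{r_k})$ is bounded by an element of $K$. Then for
all large $n$,
\[ y\approx_n h\bigl(a,l_{n+1},w(r_1|n+1),\dots,w(r_k|n+1)\bigr)\,. \]
\item[(iii)] If $y\in\A(K(S))$, $y'\in\A(K(S'))$ and $y\approx y'$, then
$y\approx y''$ for some $y''\in\A(K(S\cap S'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The formulas $c>c_n$ and $x_r\in B_{r|n}$ belong to $p$, which gives
the assertions on $c$ and $x_r$. Every element of $K(S)$ has the form
$t(a,a',c,\bar x)$ with $a,a'\in K$. For large $n$, the function
$t(a,a',\cdot)$ is constant or tends to infinity on $\cA_n$, over the
indices corresponding to $\bar x$. In the first case our element equals
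the constant value. In the second case it exceeds $K$.

(ii) Consider the term giving the code of $\fl{a'h(a,l,\bar x)}$. For
large $n$ it has been treated in the construction of $\cA_{n+1}$, with
parameters $a$ and $a'=c_n$. By (i), $\fl{c_ny}\in\Z(K)$. So this term
cannot tend to infinity over $(r_1|n+1,\dots,r_k|n+1)$, and it is constant
there. Hence the two sides of the asserted relation differ by less than
$1/c_n$.

(iii) Write $y=h(a,c,\bar x,\bar x')$ and $y'=h'(a,c,\bar x,\bar x'')$,
where $\bar x$, $\bar x'$ and $\bar x''$ are indexed by branches in
$S\cap S'$, $S\setminus S'$ and $S'\setminus S$ respectively. The term
\[ \Bigl\lfloor \bigl(|h-h'|+\tfrac{1}{l+1}\bigr)^{-1}\Bigr\rfloor \]
takes a value above $K$ at $(a,c,\bar x,\bar x',\bar x'')$. So it tends to
infinity on some $\cA_n$, over the corresponding indices. For a level $l$
of $\cA_n$, let $\bar f(l)$ list the elements of least code of the sets
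$A^l_{r|n}$, where $r$ runs through the branches indexing $\bar x'$. For
each positive $m\in K$ there is then $l^*\in K$ such that the formula
\[ c\geq l^*\ \longrightarrow\
   |h(a,c,\bar x,\bar f(c))-h'(a,c,\bar x,\bar x'')|<1/m \]
belongs to $p$. Take $y''=h(a,c,\bar x,\bar f(c))$.
\end{proof}

\subsection{Omitting limits}

We keep the notation of Section~\ref{tree}. Let $\kappa$ be an uncountable
strong limit cardinal of cofinality $\omega$, and put $\mu=2^\kappa$. Then
\[ 2^{\aleph_0}<\kappa<\mu=\kappa^{\aleph_0}=\mu^\kappa\,. \]
We assume that $|K|\leq\mu$.

\begin{definition}
A \emph{labelled tree} is a pair $(T,e)$, where $T$ is a nonempty subset
of $\bigcup_nL_n$ closed under initial segments, each $s\in T$ has exactly
$\kappa$ immediate successors in $T$, and $e$ is any function from $T$ to
$\A(K)$. A \emph{limit of $e$} along a branch $r$ of $T$ is an element $y$
such that $y\approx_n e(r|n+1)$ for all $n$.

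We call $(T,e)$ \emph{evasive} if the following holds for all $n\geq1$,
all $s\in T\cap L_n$ and all $\A$-valued functions $u(a,z)$ definable in
$K$: only countably many $z$ with $s\cat z\in T$ satisfy
\[ e(s\cat z)\approx_n u(a,z)\quad\text{for some }a\in K_{n-1}\,. \]
\end{definition}

The limits of $e$ along $r$, if there are any, form one $\approx$-class,
and they are bounded in absolute value by an element of $K$.

\begin{proposition}
\label{omit}
There is a set $S$ of at most $\mu$ branches with the following property.
Every labelled tree $(T,e)$ has a branch $r\in S$. If $(T,e)$ is evasive,
then $r$ can be chosen so that $e$ has no limit along $r$ in $\A(K(S))$.
\end{proposition}

\begin{proof}
There are at most $\mu^\kappa=\mu$ labelled trees. We may assume that
there is one, and list them as $(T_\xi,e_\xi)$ for $\xi<\mu$. We choose
branches $r_\xi$ of $T_\xi$ by recursion. Writing
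$S_\xi=\{r_\zeta:\zeta<\xi\}$, we maintain the condition:
\begin{quote}
if $\zeta<\xi$ and $(T_\zeta,e_\zeta)$ is evasive, then $e_\zeta$ has no
limit along $r_\zeta$ in $\A(K(S_\xi))$.
\end{quote}
It is preserved at limit stages, because every element of $K(S_\xi)$
involves only finitely many branches. At stage $\xi$, the tree $T_\xi$ has
$\mu$ branches $r\notin S_\xi$. We show that fewer than $\mu$ of them are
unsuitable.

First let $\zeta<\xi$, with $(T_\zeta,e_\zeta)$ evasive. By
Lemma~\ref{extension}(iii), at most one $r\notin S_\xi$ produces a limit
of $e_\zeta$ along $r_\zeta$ in $\A(K(S_\xi\cup\{r\}))$. This excludes at
most $|\xi|$ branches.

Next suppose that $(T_\xi,e_\xi)$ is evasive, and that $r$ is a branch
along which $e_\xi$ has a limit of the form
$h(a,c,x_r,x_{q_1},\dots,x_{q_k})$, with $a\in K$ and distinct
$q_i\in S_\xi$. By Lemma~\ref{extension}(ii) there is $m\geq1$ such that
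$a\in K_{m-1}$ and, for all $n\geq m$,
\[ e_\xi(r|n+1)\approx_n
   h\bigl(a,l_{n+1},w(r|n+1),w(q_1|n+1),\dots,w(q_k|n+1)\bigr)\,. \]
There are at most $|\xi|+\kappa$ possibilities for the data
$h,q_1,\dots,q_k,m,r|m$. Fix these data, but not $a$. For $n\geq m$ write
$r|n+1=s\cat z$. The right hand side above is then $u(a,z)$, for a
definable function $u$ which depends only on $s$ and the fixed data. By
evasiveness, each $s$ leaves only countably many possibilities for $z$. So
at most $2^{\aleph_0}$ branches belong to the fixed data.

In total at most $|\xi|+\kappa<\mu$ branches are excluded. Thus $r_\xi$
can be chosen, and $S=S_\mu$ is as required.
\end{proof}

\section{Constructing models with the LDP}
\label{construction}

We now prove Theorem~\ref{main-ldp}. Put $\mu=2^\kappa$, so that
$\lambda=\mu^+$.

\subsection{The chain of models}

A \emph{ladder} on an ordinal $\delta$ is an increasing sequence
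$(\delta_n)_{n<\omega}$ cofinal in $\delta$. We need an easy case of
Shelah's club guessing.

\begin{lemma}
\label{guess}
One can choose a ladder on each $\delta<\lambda$ of cofinality $\omega$ in
such a way that for every closed unbounded $\cC\subseteq\lambda$, one of
the chosen ladders consists of elements of $\cC$ of cofinality $\omega_1$.
\end{lemma}

\begin{proof}
Since $\mu^{\aleph_0}=\mu$, we can list the ladders on $\delta$ as
$\eta^j_\delta$ for $j<\mu$. Suppose that for each $j$ the choice
$(\eta^j_\delta)_\delta$ fails for some closed unbounded set $\cC_j$. The
set $\bigcap_j\cC_j$ is closed and unbounded, so it contains an increasing
$\omega$-sequence of ordinals of cofinality $\omega_1$. This sequence is
one of the $\eta^j_\delta$, a contradiction.
\end{proof}

Fix such ladders. Starting from $M_0$, we build a continuous chain
$(M_\alpha)_{\alpha<\lambda}$ of proper elementary end extensions, each of
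cardinality at most $\mu$.
\begin{itemize}
\item If $\delta$ has cofinality $\omega$, apply Section~\ref{tree} to the
models $K_n=M_{\delta_n}$. Put $M_{\delta+1}=K(S)$, with $S$ given by
Proposition~\ref{omit}.
\item For all other $\alpha$, let $M_{\alpha+1}$ be a conservative
extension of $M_\alpha$, given by Proposition~\ref{classical}(i).
\end{itemize}
The union $M$ is a $\lambda$-like elementary end extension of $M_0$.
Moreover,
\begin{equation}
\label{conservative}
M\text{ is conservative over $M_\beta$ whenever $\beta$ has cofinality }
\omega_1\,.
\end{equation}
Indeed, take $d\in M_{\beta+1}\setminus M_\beta$. The part below $d$ of a
definable subset of $M$ has a code below $2^d$, and this code lies in
$M_{\beta+1}$.

Suppose that $M$ does not have the LDP. After an affine change of
variables, we have a continuous function
\[ g:(0,1)^2\to\A(M) \]
which is definable on no box. The ordinals $\gamma$ such that $M_\gamma$
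is the universe of an elementary substructure of $(M,g)$ form a closed
unbounded set $\cC_g$. For $\gamma\in\cC_g$, the restriction of $g$ to
$M_\gamma$ is continuous, and is definable in $M_\gamma$ on no box.

Suppose that the ladder on $\delta$ lies in $\cC_g$. By elementarity, the
continuity of $g$ at a point of $K_n=M_{\delta_n}$, for a tolerance in
$K_n$, is witnessed in $K_n$. So Lemma~\ref{extension}(i) gives, for every
branch $r=(z_0,z_1,\dots)$ in $S$ with $z_n\in K_n$ for all $n$,
\begin{equation}
\label{continuity}
g(x_r)\approx_n g(z_n)\quad\text{for all }n\,.
\end{equation}

\subsection{Undefinable values}

We first show that $g$ is not even definable point by point.

\begin{lemma}
\label{pointwise}
For every box $B\subseteq(0,1)^2$ and every $\alpha<\lambda$ there is
$x\in B$ with $g(x)\notin\dcl(M_\alpha\cup\{x\})$.
\end{lemma}

\begin{proof}
We may enlarge $\alpha$ so that $B$ is coded in $M_\alpha$, and compose
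$g$ with the affine map of $(0,1)^2$ onto $B$. So assume that $B=(0,1)^2$.
Choose $b>M_\alpha$ with at least $\kappa$ predecessors. By
Lemma~\ref{guess}, choose $\delta$ whose ladder consists of elements of
$\cC_g$ of cofinality $\omega_1$, with $b\in K_0=M_{\delta_0}$. We use the
notation of Section~\ref{tree} for stage $\delta$. List the $\A$-valued
terms $h_j(a,x)$, for $j<\omega$.

For $s\in L_n$, let $H^s$ be the set of pairs $(z,y)$ in $K_n$, with
$z\in B_s$ and $y\in\A(K_n)$, such that
\[ y\approx_n h_j(a,w(s\cat z))\quad\text{for some }j\leq n
   \text{ and }a\leq b\,. \]
By \eqref{conservative}, for each $j$ the trace on $K_n$ of the relation
$|y-h_j(a,w(s\cat z))|<1/m$ in the variables $y,a,z,m$ is definable in
$K_n$. Hence $H^s$ is definable in $K_n$. For given $j,a,z$ there is at
most one $y$, so the fibres of $H^s$ have at most $(n+1)(b+1)$ elements.

By Lemma~\ref{selection}, applied in $K_n$, every box of $K_n$ inside
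$B_s$ contains a point $z\in K_n$ with $(z,g(z))\notin H^s$. As
$b\in K_n$, there are at least $\kappa$ pairwise disjoint such boxes. We
can therefore build a labelled tree $(T,0)$ such that $z\in K_n$ and
$(z,g(z))\notin H^s$ whenever $s\in L_n$ and $s\cat z\in T$.

Let $r=(z_0,z_1,\dots)\in S$ be a branch of $T$, and put $x=x_r$. Suppose
that $g(x)=h_j(a,x)$ with $a\in M_\alpha$. By \eqref{continuity}, $|g(x)|$
is bounded by an element of $K$. So \eqref{continuity} and
Lemma~\ref{extension}(ii) give, for large $n$,
\[ g(z_n)\approx_n g(x)\approx_n h_j(a,w(r|n+1))\,. \]
For $n\geq j$ this says that $(z_n,g(z_n))\in H^{r|n}$, a contradiction.
\end{proof}

Next we find many points of which a definable function can predict only a
few values.

\begin{lemma}
\label{evade}
For every box $B\subseteq(0,1)^2$ and every $\alpha<\lambda$ there are an
ordinal $\gamma=\gamma(B,\alpha)<\lambda$ and a set
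$P(B,\alpha)\subseteq B\cap M_\gamma$ of cardinality $\kappa$ with the
following property. For every $\A$-valued function $u(a,z)$ definable in
$M$, there are only countably many $z\in P(B,\alpha)$ for which some
$a\in M_\alpha$ satisfies
\begin{equation}
\label{predict}
|g(z)-u(a,z)|<1/m\quad\text{for all positive }m\in M_\gamma\,.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{pointwise}, choose points $z_i\in B$ and strictly increasing
ordinals $\alpha_i\geq\alpha$, for $i<\kappa$, such that
\[ g(z_i)\notin\dcl(M_{\alpha_i}\cup\{z_i\})\quad\text{and}\quad
   z_i,\,g(z_i)\in M_{\alpha_{i+1}}\,. \]
These conditions force the $z_i$ to be distinct. Let $P(B,\alpha)$ be the
set of all $z_i$, and put $\gamma=\sup_i\alpha_i$.

Suppose that for some $u$ there are uncountably many $i$ such that $z_i$
satisfies \eqref{predict} for some $a_i\in M_\alpha$. Consider the first
$\omega_1$ of these $i$, and let $\beta\leq\gamma$ be the supremum of the
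corresponding $\alpha_i$. By \eqref{conservative}, the trace on $M_\beta$
of the relation $|y-u(a,z)|<1/m$ is definable in $M_\beta$. The parameters
of a definition lie in $M_{\alpha_i}$ for one of the $i$ under
consideration. Now $g(z_i)$ is the unique $y\in\A(M_\beta)$ such that this
relation holds at $(y,a_i,z_i,m)$ for all positive $m\in M_\beta$. Thus
$g(z_i)\in\dcl(M_{\alpha_i}\cup\{z_i\})$, a contradiction.
\end{proof}

\subsection{A point with no image}

\begin{proof}[Proof of Theorem~\ref{main-ldp}]
By Lemma~\ref{guess} there is $\delta$ whose ladder lies in $\cC_g$ and
satisfies $\gamma(B,\alpha)<\delta_n$ whenever $B$ is coded in
$K_n=M_{\delta_n}$ and $\alpha<\delta_n$. Put $\delta_{-1}=0$. Define a
labelled tree $(T,e)$ for stage $\delta$ as follows. The immediate
successors of $s\in T\cap L_n$ are the $s\cat z$ with
$z\in P(B_s,\delta_{n-1})$; note that these $z$ lie in $K_n$. The labels
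are $e(\emptyset)=0$ and $e(s\cat z)=g(z)$. By Lemma~\ref{evade}, $(T,e)$
is evasive.

By Proposition~\ref{omit}, $T$ has a branch $r\in S$ along which $e$ has
no limit in $\A(M_{\delta+1})$. On the other hand, $g(x_r)\in\A(M)$ is
such a limit, by \eqref{continuity}. Since $c>K$, so is
\[ y=\fl{c\,g(x_r)}/c\,. \]
The numerator is bounded in absolute value by an element of
$M_{\delta+1}$, which is an initial segment of $M$. Hence
$y\in\Q(M_{\delta+1})$. This contradiction shows that $M$ has the LDP.
\end{proof}

\section{Recovering arithmetic from the order}
\label{recovering}

\subsection{Recovering an initial segment}

For $N\models\PA$ and an uncountable cardinal $\lambda$, let $N[\lambda]$
be the set of elements with fewer than $\lambda$ predecessors. It is an
initial segment closed under addition and multiplication. For $x\leq y$,
we have $y-x\in N[\lambda]$ if and only if the interval from $x$ to $y$
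has fewer than $\lambda$ elements. So $N[\lambda]$ and $N/N[\lambda]$, as
ordered sets, depend only on $(N,<)$.

\begin{proposition}
\label{recover}
Let $\lambda$ be regular and uncountable, and let $I\models\PA$ be a
$\lambda$-like model with the LDP. Let $N\models\PA$. Suppose that
$|N[\lambda]|=\lambda$, and that $N/N[\lambda]$ has a convex subset order
isomorphic to $\Q(I)$. Then $N[\lambda]\cong I$ as ordered semirings.
\end{proposition}

\begin{proof}
Write $N_0=N[\lambda]$. Let $G$ be the quotient of $(\Q(N),+)$ by the
convex subgroup generated by $N_0$, and let $\overline{x}$ denote the
class of $x$. Then $G$ is a divisible ordered abelian group whose
nonnegative part is $N/N_0$.

\mn\textit{Step 1: addition.}
After a translation, we have an order isomorphism $\pi$ from a convex open
neighbourhood of $0$ in $G$ onto $\Q(I)$. Near $(0,0)$, addition in $G$ is
carried by $\pi$ to a continuous function. By the LDP, this function is
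definable on the image of some product $J_1\times J_2$ of open intervals.
Choose $p_i\in J_i$ and $\varepsilon>0$ with $p_i\pm\varepsilon\in J_i$.
Put $U=(-\varepsilon,\varepsilon)$, and identify $U$ with an interval of
$\Q(I)$ by the map $x\mapsto\pi(p_1+x)$. From now on, a relation on $U$ is
called \emph{definable} if it is definable in $I$ under this
identification.

For $x,y,z\in U$, we have $x+y=z$ if and only if there is $y'\in J_2$ with
\[ p_1+y'=(p_1+y)+p_2\quad\text{and}\quad(p_1+x)+y'=(p_1+z)+p_2\,. \]
Hence the graph of addition on $U$ is definable.

\mn\textit{Step 2: two functions of Takagi type.}
Let $E$ be either $N$ or the set $\mathrm{Sq}$ of squares of $N$. Working
in $N$, put $b_j=2^{2^j}$, so that $b_{j+1}=b_j^2$. For $j\geq1$ and
$x=qb_j+y$ with $0\leq y<b_j$, define
\[ \tau_j(x)=\begin{cases}
   \min(y,b_j-y) & \text{if $(q \bmod b_j)=2i+1$ for some $i\in E$,}\\
   0 & \text{otherwise.}\end{cases} \]
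The function $\tau_j$ is $1$-Lipschitz, has period $b_{j+1}$, vanishes on
$[0,b_j]$, and is affine between consecutive multiples of $b_j/2$. So
\[ W_E(x)=\sum_{j\geq1}2^{-j}\tau_j(x) \]
is an $N$-finite sum, and it defines a nonnegative $1$-Lipschitz function
$N\to\Q(N)$ with $W_E(0)=0$. It induces a continuous function
$\overline{W}_E$ from $(0,\varepsilon)$ to $[0,\varepsilon)$. Applying the
LDP twice, we find an interval $J\subseteq(0,\varepsilon)$ on which both
$\overline{W}_N$ and $\overline{W}_{\mathrm{Sq}}$ are definable.

Choose $a\in N\setminus N_0$ such that $3\overline{a}$ is less than the
length of $J$. Let $j$ be largest with $b_{j+1}\leq a$, and put $b=b_j$.
Since $b_{j-1}^{\,8}=b_{j+2}>a$, both $b_{j-1}$ and $b$ lie above $N_0$.
Since $b^2\leq a$, there is a multiple $p$ of $b^2$ such that the classes
of $p$ and $p+b^2$ lie in $J$.

For $0\leq x\leq b^2/2-b$ we claim that
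\begin{multline}
\label{difference}
\bigl(W_E(p+x+b)-W_E(p+x)\bigr)-\bigl(W_E(p+b)-W_E(p)\bigr)\\
 =2^{-j}\bigl(\tau_j(x+b)-\tau_j(x)\bigr)\,.
\end{multline}
Indeed, for $k<j$ the function $\tau_k$ has period $b$. For $k>j$ it is
affine on $[p,p+b^2/2]$. In both cases it contributes nothing. Finally
$\tau_j$ has period $b^2$ and vanishes at $0$ and $b$.

Let $X_E\subseteq U$ be the set of classes $\overline{x}$, for
$0\leq x\leq b^2/2-b$, at which \eqref{difference} has positive class in
$G$. The left hand side, together with Step~1, shows that $X_E$ is
definable. We describe it using the right hand side. For $i\in N_0$ put
\[ P_i=\bigl\{\,\overline{2ib+y} : 0\leq y\leq b,\
   \overline{2^{-j}\min(y,b-y)}>0\,\bigr\}\,. \]
The right hand side of \eqref{difference} is at most $0$ for
$(2i+1)b\leq x\leq(2i+2)b$. At $x=2ib+y$ with $0\leq y\leq b$, it equals
$2^{-j}\min(y,b-y)$ if $i\in E$, and $0$ otherwise. Therefore
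\begin{equation}
\label{pieces}
X_E\cap\bigl[0,\overline{2nb}\,\bigr]=\bigcup_{i\in E,\ i<n}P_i
\qquad\text{for all }n\in N_0\,.
\end{equation}
Each $P_i$ is nonempty: take $y=b/2$, and note that $2^{-j}b\geq b_{j-1}$.
Moreover, $P_i$ lies strictly between $\overline{2ib}$ and
$\overline{(2i+1)b}$. So two points of the same $P_i$ are at distance less
than $\overline{b}$, while points of different $P_i$ are at distance
greater than $\overline{b}$.

\mn\textit{Step 3: counting in $I$.}
Let $\Xi$ be the set of those $\xi\in X_N$ which have the least code in
$I$ among all points of $X_N$ at distance less than $\overline{b}$ from
$\xi$. The set $\Xi$ is definable. For each $i\in N_0$ it contains exactly
one point $\xi_i$ of $P_i$. For $n\in N_0$, the set
\[ \Xi_n=\Xi\cap\bigl[0,\overline{2nb}\,\bigr]=\{\xi_i:i<n\} \]
is definable and has cardinality less than $\lambda$. Since $I$ is
$\lambda$-like and $\lambda$ is regular, $\Xi_n$ is $I$-finite. Let
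$\phi(n)\in I$ be its number of elements in the sense of $I$. We show that
$\phi:N_0\to I$ is an isomorphism.

Clearly $\phi(0)=0$, $\phi(1)=1$, and $\phi$ is strictly increasing.
Translation by $\overline{2nb}$ maps $P_i$ onto $P_{n+i}$. Hence
$\xi_i\mapsto\xi_{n+i}$ is a definable bijection from $\Xi_{n'}$ onto
$\Xi_{n+n'}\setminus\Xi_n$, and so
\[ \phi(n+n')=\phi(n)+\phi(n')\,. \]
If $m<\phi(n)$, then some element $\xi_i$ of the ordered $I$-finite set
$\Xi_n$ has exactly $m$ predecessors in it, and $\phi(i)=m$. Thus the
image of $\phi$ is an initial segment of $I$. It has cardinality
$\lambda$, so it is all of $I$.

It remains to treat multiplication. Put $S=\{\phi(i^2):i\in N_0\}$. By
\eqref{pieces}, the part of $S$ below $\phi(n)$ is the set of positions in
$\Xi_n$ of the elements of $X_{\mathrm{Sq}}$. So it is $I$-finite. The
first two elements of $S$ are $0$ and $1$. By additivity, the gap in $S$
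following $\phi(i^2)$ is $2\phi(i)+1$, so each gap exceeds the previous
one by $2$. Induction in $I$, applied to the bounded parts of $S$, now
shows that $S$ is the set of squares of $I$. If $\phi(i^2)=m^2$, then
comparing the following gaps gives $m=\phi(i)$. Thus $\phi$ preserves
squaring. Since $2xy+x^2+y^2=(x+y)^2$, it preserves multiplication.
\end{proof}

The isomorphism just obtained is unique:

\begin{lemma}
\label{rigid}
A model $I$ with the LDP has no nontrivial automorphism.
\end{lemma}

\begin{proof}
An automorphism $\sigma$ of $I$ extends to an automorphism of the ordered
field $\Q(I)$. This extension is continuous, hence definable on some
interval $[q,q+\varepsilon]$. For positive $m\in I$ we have
\[ \sigma(m)=\frac{\sigma(\varepsilon)}{\sigma(q+\varepsilon/m)-\sigma(q)}\,. \]
So $\sigma$ is definable on $I$, and by induction it is the identity.
\end{proof}

\subsection{Stacking initial segments}

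To apply Proposition~\ref{recover}, we must place a copy of $\Q(I)$ on top
of $I$. The following lemma is standard; compare \cite{BK}.

\begin{lemma}
\label{inner}
Let $I\models\PA$ be nonstandard and let $1\leq n<\omega$. Let
$\Gamma(\bar x)$ be a recursive set of formulas, containing the axioms of
$\PA$ and satisfied by a tuple $\bar d$ in $I$. Then $I$ has a
$\Sigma_n$-elementary end extension $J\models\Gamma(\bar d)$ such that the
nonzero elements of $J/I$ form an ordered set isomorphic to $\Q(I)$.
\end{lemma}

\begin{proof}
Work in $I$, naming its elements by numerals, and take a new constant
$e$. Let $\Theta_m$ consist of the finitely many axioms of $\PA^-$, the
true $\Sigma_n$ and $\Pi_n$ sentences, the first $m$ members of
$\Gamma(\bar d)$, and the sentences $e>a$ for $a\in I$. In any given proof
from $\Theta_m$ we can replace $e$ by a large numeral. So by
Proposition~\ref{classical}(ii), $\Theta_m$ is consistent in $I$ for all
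standard $m$. By overspill it is consistent for some nonstandard $m$.

Proposition~\ref{classical}(iii) gives a model $J$ of this theory,
definable in $I$. The values of the numerals form a definable proper
initial segment of $J$, which we identify with $I$. Then $J$ is a
$\Sigma_n$-elementary end extension satisfying $\Gamma(\bar d)$.
Representing classes by their elements of least code, we see that the
nonzero elements of $J/I$ form a linear order definable in $I$. It is
dense and has no endpoints. Cantor's back and forth argument, carried out
in $I$, gives an isomorphism with $\Q(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-order}]
Let $M_0\models\PA$, and let $(\varphi_k(x))_{k<\omega}$ be a recursive
list of all formulas in one variable. By compactness, $M_0$ has an
elementary extension $J_0$ containing elements $b>M_0$ and $d$ such that
\[ \forall x<b\ \bigl(\varphi_k(x)\leftrightarrow
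   \langle k,x\rangle\in d\bigr)\qquad\text{for all }k<\omega\,. \]
Here $d$ is regarded as the code of a finite set. Let $\Gamma(b,d)$
consist of these formulas and the axioms of $\PA$.

We build a chain of end extensions
\[ J_0\prec I_0\subset J_1\prec I_1\subset J_2\prec\cdots \]
of models of $\Gamma(b,d)$. Given $J_n$, Theorem~\ref{main-ldp} provides a
regular cardinal $\lambda_n>|J_n|$ and a $\lambda_n$-like elementary end
extension $I_n$ with the LDP. Given $I_n$, Lemma~\ref{inner} provides a
$\Sigma_{n+1}$-elementary end extension $J_{n+1}$.

Let $M$ be the union of the chain. Each $I_n$ is a
$\Sigma_{n+1}$-elementary substructure of $M$, so $M\models\Gamma(b,d)$.
In particular $M\models\PA$. For $a\in M_0$, the truth of $\varphi_k(a)$
is equivalent to $\langle k,a\rangle\in d$ both in $J_0$ and in $M$. Hence
$M_0\prec M$. By construction $M[\lambda_n]=I_n$, and $M/I_n$ has a convex
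subset isomorphic to $\Q(I_n)$.

Now let $N\models\PA$ be order isomorphic to $M$. Then
$N=\bigcup_nN[\lambda_n]$, and for each $n$ the hypotheses of
Proposition~\ref{recover} hold for $\lambda_n$, $I_n$ and $N$. We obtain
isomorphisms
\[ \phi_n:N[\lambda_n]\to I_n\,. \]
Since $\phi_{n+1}$ preserves the number of predecessors of an element, it
maps $N[\lambda_n]$ onto $I_n$. By Lemma~\ref{rigid} it extends $\phi_n$.
The union of the $\phi_n$ is an isomorphism from $N$ onto $M$.
\end{proof}

\section{Applications}
\label{applications}

We return to ordered fields. The LDP rules out an exponential on $R(M)$
even on an arbitrarily small neighbourhood of $0$.

\begin{proposition}
\label{germ}
Let $M$ be a nonstandard model of $\PA$ with the LDP. Then no nonzero
convex subgroup of $(R(M),+)$ is isomorphic, as an ordered group, to a
convex subgroup of $(R(M)^{>0},\times)$.
\end{proposition}

\begin{proof}
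Suppose that $f$ is such an isomorphism. It is continuous, so by the LDP
it is definable on some interval of $\Q(M)$. Since $f(x)=f(q+x)/f(q)$, it
is definable on $\Q(M)\cap[0,\varepsilon]$ for some positive
$\varepsilon\in\Q(M)$. Choose $m\in M$ so large that
\[ \alpha=\frac{4m+2}{4m+1}<f(\varepsilon)\,, \]
and put $\xi=f^{-1}(\alpha)\in(0,\varepsilon)$. For $q\in\Q(M)\cap(0,1]$
we have
\[ f(q\xi)=\sup\{f(q') : q'\in\Q(M),\ 0\leq q'<q\xi\}\,, \]
the supremum being taken in $\A(M)$. So the function $q\mapsto f(q\xi)$ is
definable.

Fix a nonstandard $n\in M$ and put $\beta=f(\xi/n)\in R(M)$. Induction in
$M$ shows that $f(k\xi/n)=\beta^k$ for $1\leq k\leq n$, with powers taken
in the sense of $M$. Hence $\beta$ is a root of
\[ (4m+1)X^n-(4m+2)\,. \]
By Eisenstein's criterion at the prime $2$, applied in $M$, this
polynomial is irreducible. So $\beta$ has degree $n$ in the sense of $M$.
But the elements of $R(M)$ have standard degree, a contradiction.
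\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-exp}]
The first assertion is contained in Proposition~\ref{germ}. For the
second, apply Theorem~\ref{main-ldp} to an $\aleph_1$-saturated model
$M_0$ of the given completion. Then $\Q(M_0)$ already has residue field
$\mathbb{R}$.
\end{proof}

The field $R(M)$ so obtained admits a left exponential by \cite{CDK}. Its
residue field admits an exponential, and so does its completion \cite{J}.
Its valuation ideal and its group of $1$-units have isomorphic skeletons,
but they are not isomorphic as ordered groups. In particular, they do not
both admit valuation bases, in contrast to the fields treated in
\cite{KKL}.

Finally, we restate Theorem~\ref{main-order} in terms of valuations. The
result should be compared with the theorem of \cite{MSS} on value groups
quoted in the introduction.

\begin{corollary}
Let $M$ be as in Theorem~\ref{main-order}, and let $N\models\PA$. Let $F$
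and $F'$ be ordered fields with integer parts $\Z(M)$ and $\Z(N)$
respectively. If $vF$ and $vF'$ are isomorphic as ordered sets, then
$N\cong M$. In particular, $R(M)$ has, up to isomorphism, exactly one
integer part whose nonnegative part is a model of $\PA$.
\end{corollary}

\begin{proof}
Every positive element of $F$ lies between $2^m$ and $2^{m+1}$ for some
$m\in\Z(M)$. So, as in \cite{CDK,MSS}, the map $m\mapsto v(2^{-m})$
induces an isomorphism of ordered groups $\Z(M)/\Z\to vF$. Thus $(M,<)$
consists of $\omega$, followed by one copy of $\Z$ for each positive
element of $vF$. The same holds for $N$ and $vF'$. After a translation, an
order isomorphism $vF\to vF'$ sends $0$ to $0$. Hence $(M,<)\cong(N,<)$,
and Theorem~\ref{main-order} applies.
\end{proof}

\end{document}
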